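\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{\bar{\mathfrak p}}
\newcommand{\n}{\mathfrak n}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\DD}{\mathbf D}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
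\DeclareMathOperator{\Acc}{Acc}

\title[The dimension of spaces of Bianchi cusp forms]{From Floquet exponents to the dimension of spaces of Bianchi cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F75; Secondary 11F80, 12H25}
\keywords{Bianchi modular forms, base change, parabolic cohomology, $p$-adic differential equations.}

\begin{document}

\begin{abstract}
Let $K$ be any imaginary quadratic field. We prove that almost all cuspidal Bianchi eigenforms over $K$ of a fixed level, ordered by weight, are twists of base changes from $\QQ$. This gives an asymptotic formula for the dimension of the cuspidal cohomology of every Bianchi group, valid along a set of weights of density one. The proof treats a form which is not a base change as an unlikely intersection of two crystalline loci, and counts such intersections using the Floquet exponents of $p$-adic differential equations.
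\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Kar}, Karabulut attaches parabolic cocycles to sums of powers of binary Hermitian forms over the Euclidean imaginary quadratic rings $\OO_d$, $d=1,2,3,7,11$. The cocycles take values in
\[
V_{k,k}=\Sym^k\CC^2\otimes\overline{\Sym^k\CC^2},
\]
and the parabolic cocycles are parametrized by an explicit space $W_{k,k}$ of polynomials. Computer calculations lead him to conjecture dimension formulas for odd $k$, such as $\dim W_{k,k}=\lfloor (k-1)/3\rfloor+1$ when $d=1$. Since
\begin{equation}\label{W}
\dim W_{k,k}=\dim H^1_{\rm cusp}(\SL_2(\OO_d),V_{k,k})+1\qquad(k\ge1),
\end{equation}
these conjectures are instances of a basic problem: to find the dimension of the space of Bianchi cusp forms of weight $k+2$. The trace formula does not solve it, because $\SL_2(\CC)$ has no discrete series.

Let $K$ be an imaginary quadratic field with ring of integers $\OO$ and discriminant $d_K$, and let $\Gamma\subset\SL_2(\OO)$ be a congruence subgroup. Write $H^1_{\rm bc}\subset H^1_{\rm cusp}$ for the contribution of the twists, by Hecke characters, of base changes from $\QQ$. We call all other eigenforms \emph{genuine}. The best general results known to us are the following.

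\begin{thm}[Finis--Grunewald--Tirao \cite{FGT}, Fu \cite{Fu}]\label{known}\leavevmode
\begin{enumerate}
\item There is an explicit constant $c_K\ge0$ such that
\[
\dim H^1_{\rm bc}(\SL_2(\OO),V_{k,k})=\Big(\frac1{24}\prod_{p^\nu\|d_K}(p^\nu+1)+(-1)^{k+1}c_K\Big)k+O(1).
\]
\item For every $\Gamma$ we have $\dim H^1_{\rm cusp}(\Gamma,V_{k,k})=O(k)$.
\end{enumerate}
\end{thm}

Fu's bound in (2) followed the bounds $O(k^2/\log k)$ of \cite{FGT}, $O(k^{5/3+\epsilon})$ of Marshall \cite{Ma} and $O(k^{3/2+\epsilon})$ of Hu \cite{Hu}. It determines the order of growth, but it allows the genuine forms to outnumber the base changes. Computations \cite{FGT,RS} show that genuine forms exist and suggest that they are rare. So do the results of Calegari--Mazur \cite{CM} and Serban \cite{Se} on particular $p$-adic families. Our main result proves that they are rare, for every field and every level.

\begin{thm}\label{main}
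Let $K$ be an imaginary quadratic field and let $\Gamma\subset\SL_2(\OO)$ be a congruence subgroup. Then
\[
\sum_{k\le X}\big(\dim H^1_{\rm cusp}(\Gamma,V_{k,k})-\dim H^1_{\rm bc}(\Gamma,V_{k,k})\big)=o(X^2).
\]
\end{thm}

Together with Theorem \ref{known}(1), this gives an asymptotic dimension formula.

\begin{cor}\label{dimension}
For every imaginary quadratic field $K$,
\[
\sum_{k\le X}\dim H^1_{\rm cusp}(\SL_2(\OO),V_{k,k})\sim\frac{X^2}{48}\prod_{p^\nu\|d_K}(p^\nu+1).
\]
Moreover, as $k\to\infty$ outside a set of density zero,
\[
\dim H^1_{\rm cusp}(\SL_2(\OO),V_{k,k})=\Big(\frac1{24}\prod_{p^\nu\|d_K}(p^\nu+1)+(-1)^{k+1}c_K\Big)k+o(k).
\]
\end{cor}

For example, $c_K=1/8$ when $d=1,2$ and $c_K=0$ when $d=3,7,11$. By \eqref{W}, along almost all odd $k$ we get
\[
\frac{\dim W_{k,k}}{k}\longrightarrow\frac13,\ \frac12,\ \frac16,\ \frac13,\ \frac12\qquad\text{for } d=1,2,3,7,11.
\]
These are the rates predicted by the tables and conjectures of \cite{Kar}. We do not prove the exact formulas conjectured there.

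Theorem \ref{main} is deduced in Section \ref{global} from a statement about one prime. If an eigenform $\pi$ has Satake parameters $\alpha,\beta$ at $\p$, put
\[
\tau_\p(\pi)=(\alpha+\beta)^2/\alpha\beta .
\]
Call a set of eigenforms of fixed level \emph{thin} if it has $o(X^2)$ elements with $k\le X$, and \emph{thick} otherwise.

\begin{thm}\label{local}
Let $p\ge5$ be a prime which splits as $\p\pb$ in $K$ and is prime to the level. Every thick set of eigenforms has a thick subset on which a relation
\[
c_0+c_1\tau_\p(\pi)+c_2\tau_{\pb}(\pi)=0
\]
holds, with a fixed nonzero $(c_0,c_1,c_2)\in\QQ^3$.
\end{thm}

The proof of Theorem \ref{local} takes up the rest of the paper. In Section \ref{surface} we use the $p$-adic Langlands correspondence to place the forms on a $p$-adic surface. The surface carries two families of representations of $G_{\QQ_p}$, and the forms are points where both are crystalline. In Section \ref{systems} we attach to each family a differential equation on an annulus, and in Section \ref{kam} we construct its Floquet exponent $\nu$. At a crystalline point of weight $k$, the exponent is essentially an integer of size $O(k)$.

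A thick set therefore gives $\gg X^2$ integer points $(k,\nu_1,\nu_2)$ of height $O(X)$ on a surface in $\ZZ_p^3$. This forces $d\nu_2=c\,d\nu_1$ along the curves of constant weight, with $c\in\QQ$. Finally, $\nu$ has a square root singularity at each crystalline point, and the shape of that singularity determines $\tau$. Comparing the two singularities gives the relation. This is carried out in Section \ref{proof}.

Several of our tools are adapted from elsewhere. Proposition \ref{almost} uses Dwork's construction \cite{Dw} of the exponents of Christol and Mebkhout \cite{ChM}. The iteration in Section \ref{kam} is a $p$-adic version of Eliasson's scheme for quasi-periodic Schr\"odinger operators \cite{El}, with nonresonant terms removed as in Hou--You \cite{HY}. Proposition \ref{privalov} is an analogue of Privalov's uniqueness theorem, and the count of integer points is a simple case of the idea of Bombieri and Pila \cite{BP}.

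\section{Reduction to a single prime}\label{global}

\subsection{Preliminaries}
Fix an ideal $\n=\bar\n$ such that $\Gamma\supset\Gamma(\n)$ and the principal congruence subgroup $U(\n)\subset\GL_2(\widehat\OO)$ is neat. For $k\ge1$, let $\F_k$ be the set of cuspidal automorphic representations of $\GL_2(\mathbb A_K)$ which have a $U(\n)$-fixed vector, and whose archimedean component is unitarily induced from $(z/|z|)^{k+1}\otimes(z/|z|)^{-k-1}$. We refer to $k$ as the weight.

Up to a power of $|\det|$, these are the representations which contribute to cuspidal cohomology of level $U(\n)$ with coefficients in $V_{k,k}$. Each contributes a space of dimension bounded in terms of $\n$. So Theorem \ref{main} will follow once we show that the genuine elements of $\F=\bigcup_k\F_k$ form a thin set. By Theorem \ref{known}(2),
\begin{equation}\label{linear}
\#\F_k=O(k).
\end{equation}

The \emph{density} of $S\subset\F$ is $\limsup X^{-2}\sum_{k\le X}\#(S\cap\F_k)$. To \emph{shrink} a thick set means to replace it by a thick subset. By \eqref{linear}, the forms whose weight lies in a compact open subset of $\ZZ_p$ of measure $\epsilon$ have density $O(\epsilon)$.

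\subsection{Proof of Theorem \ref{main}, assuming Theorem \ref{local}}
Fix a prime $\ell$, and let $\mathcal G$ be the Galois group of the maximal extension of $K$ unramified outside $\ell\n d_K$. By \cite{HLTT,Sch}, each $\pi\in\F$ has an associated semisimple representation $r_\pi:\mathcal G\to\GL_2(\overline\QQ_\ell)$. If $\tau=\mathrm{tr}^2/\det$, then $\tau(r_\pi(\mathrm{Frob}_\p))=\tau_\p(\pi)$. Let $\mathbb Pr_\pi$ be the projectivization of $r_\pi$, and let $\pi^c$ be the Galois conjugate of $\pi$.

\begin{lem}\label{image}\leavevmode
\begin{enumerate}
\item If $\mathbb Pr_\pi$ and $\mathbb Pr_{\pi'}$ are conjugate, then $\pi$ and $\pi'$ have the same weight. If this happens with $\pi'=\pi^c$, then $\pi$ is not genuine.
\item Outside a thin set, $\mathbb Pr_\pi$ has Zariski dense image in $\PGL_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The adjoint lifts agree, so $\pi'=\pi\otimes\chi$ by \cite[Theorem 4.1.2]{Ra}. Comparing archimedean components shows that the weights agree and that $\chi_\infty=1$.

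Suppose $\pi'=\pi^c$. Central characters give $\chi^2=\omega_\pi^c/\omega_\pi$, and $\pi\cong\pi\otimes\chi\chi^c$. We use the second assertion only when $\mathbb Pr_\pi$ has dense image, and we understand it with this proviso. Then $\pi$ has no self-twist, so $\chi\chi^c=1$. Hence the restriction of $\chi$ to $\mathbb A_\QQ^\times$ is trivial or is the quadratic character of $K$. The latter is nontrivial at infinity, so the restriction is trivial. Therefore $\chi=\psi^c/\psi$ for a Hecke character $\psi$. Now $\pi\otimes\psi^{-1}$ is Galois invariant, and so it is a base change.

(2) If $r_\pi$ were reducible, its constituents would come from Hecke characters \cite{He}, which contradicts cuspidality. If $r_\pi$ is dihedral, then $\pi$ is induced from a Hecke character of bounded conductor of one of finitely many quadratic extensions of $K$. This gives $O(1)$ forms in each weight. Finally, $\mathcal G$ has only finitely many projective representations with image $A_4$, $S_4$ or $A_5$, and by (1) they account for finitely many weights.
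\end{proof}

Suppose that the genuine forms are thick. By Lemma \ref{image}, so is the set $S$ of genuine forms with dense projective image. Only finitely many systems of Hecke eigenvalues modulo $\ell$ occur at a fixed level. So the $r_\pi$ define points of a Noetherian scheme, the disjoint union of the spectra of finitely many pseudodeformation rings of $\mathcal G$. Choose a closed subset $\mathcal Y$ which is minimal among those containing a thick subset of $S$.

For a split prime $p\nmid6\ell\n$, the relation in Theorem \ref{local} is a Zariski closed condition, and it holds on a thick subset of $S\cap\mathcal Y$. By minimality it holds on all of $\mathcal Y$. Pick $\pi_1,\pi_2,\pi_3\in S\cap\mathcal Y$ with distinct weights. Then
\begin{equation}\label{det}
\det\big(1,\ \tau(r_{\pi_j}(g)),\ \tau(r_{\pi_j^c}(g))\big)_{j=1,2,3}=0
\end{equation}
for the Frobenius elements $g$ of almost all split primes. By Chebotarev's theorem, \eqref{det} holds for all $g\in\mathcal G$.

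The six representations $\mathbb Pr_{\pi_j},\mathbb Pr_{\pi_j^c}$ have dense images and are pairwise nonconjugate. The group $\PGL_2$ is simple and its algebraic automorphisms are inner. So Goursat's lemma shows that the joint image is dense in $\PGL_2^6$. This contradicts \eqref{det}. \qed

\section{The surface attached to a thick set}\label{surface}

From now on $p$ is as in Theorem \ref{local} and $S\subset\F$ is thick. We write $|\cdot|$ for the $p$-adic absolute value, $|\cdot|_\infty$ for the usual one, and $\log$ of a real number for its logarithm to base $p$. The equations $\tau=4$ and $\tau=(p+1)^2/p$ are relations of the required kind. So we may assume that
\begin{equation}\label{generic}
\tau_\p(\pi),\ \tau_{\pb}(\pi)\notin\{4,\ (p+1)^2/p\}\qquad(\pi\in S).
\end{equation}

Let $\langle\chi\rangle$ be the projection of the cyclotomic character to $1+p\ZZ_p$, viewed also as a character of $\QQ_p^\times$. Call a two-dimensional representation $\rho$ of $G_{\QQ_p}$ \emph{$k$-crystalline} if $\rho\otimes\langle\chi\rangle^{k/2}$ is crystalline with Hodge--Tate weights $0,k+1$.

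\begin{prop}\label{Y}
After shrinking $S$, there exist a smooth affinoid surface $Y$ over a finite extension of $\QQ_p$, a smooth morphism $\lambda:Y\to\mathbb A^1$, two rank two families $\rho_1,\rho_2$ of representations of $G_{\QQ_p}$ over $Y$, and a map $\pi\mapsto z_\pi$ from $S$ to $Y(\overline\QQ_p)$ with fibres of bounded size, such that:
\begin{enumerate}
\item Each $\rho_i$ has constant determinant, and its Sen weights differ by $\pm\lambda$.
\item If $\pi$ has weight $k$, then $\lambda(z_\pi)=k+1$ and both $\rho_i$ are irreducible and $k$-crystalline at $z_\pi$. Their Frobenius eigenvalues satisfy $(\alpha+\beta)^2/\alpha\beta=\tau_\p(\pi)$ and $\tau_{\pb}(\pi)$ respectively.
\item Neither $\rho_i$ is $k$-crystalline to infinite order at $z_\pi$ along the curve $\lambda=k+1$.
\end{enumerate}
\end{prop}

We call the $z_\pi$ \emph{classical points}.

\subsection{Completed cohomology}
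Let $G=\GL_2(\QQ_p)$ and $V_k=\Sym^k\otimes(\langle\chi\rangle\circ\det)^{-k/2}$. Let $H_n$ be the principal congruence subgroup of level $p^n$ in $\SL_2(\ZZ_p)$. We take coefficients in a sufficiently large finite extension $E$ of $\QQ_p$, and write $\Lambda(H)=\OO_E[[H]][1/p]$.

The completed cohomology $\widetilde H^1$ of tame level $U(\n)$ is an admissible unitary Banach representation of $G\times G$ \cite{Em1}. After a twist by $\langle\chi\rangle^{-k/2}$, each $\pi\in\F_k$ gives an embedding into $\widetilde H^1\otimes\overline\QQ_p$ of an unramified twist of $(V_k\otimes\pi_\p)\otimes(V_k\otimes\pi_{\pb})$. Only finitely many central characters occur. Shrinking $S$, we fix one of them, and let $\Pi\subset\widetilde H^1$ be its eigenspace.

Nontrivial irreducible representations of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ have no Lie algebra cohomology. So Emerton's spectral sequence \cite{Em1} embeds $\Hom_{H_1\times H_1}(V_j\otimes V_k,\Pi)$ in classical $H^1$ of a fixed level. For $j\ne k$ there is no cuspidal cohomology, and the boundary cohomology has bounded dimension \cite[\S1]{FGT}. On the other hand, in a finitely generated $\Lambda(H_1)$-module of positive rank the multiplicity of $V_k$ as a quotient is unbounded \cite[Theorem 1.4]{Fu}. Therefore, for each $j\ge1$,
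\begin{equation}\label{torsion}
\text{the dual of }\Pi_j=\Hom_{H_1\times1}(V_j,\Pi)\text{ is a torsion $\Lambda(H_1)$-module.}
\end{equation}
Here $H_1$ acts through the second factor.

For $j\in\ZZ_p$, let $\U^\circ_{n,j}$ be the $p$-adic completion of the enveloping algebra of $p^n\mathfrak{sl}_2(\OO_E)$, with the Casimir element specialized to its value in highest weight $j$. Put $\U_{n,j}=\U^\circ_{n,j}[1/p]$. The reduction of $\U^\circ_{n,j}$ is filtered by degree. Its associated graded ring is the coordinate ring of the nilpotent cone, a two-dimensional domain. Affinoid Verma modules are faithful over the Iwasawa algebra \cite[Theorem 5.4]{AW}, so
\begin{equation}\label{inject}
\Lambda(H_{n+1})\longrightarrow\U_{n,j}\quad\text{is injective.}
\end{equation}
For $n=0$ this is also \cite[Theorem 1.5]{Fu}.

\begin{lem}\label{ordinary}
The forms in $S$ which are ordinary at $\p$ or at $\pb$ form a thin set.
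\end{lem}

\begin{proof}
By symmetry it is enough to treat $\p$. Let $T_1\cong\ZZ_p$ be the diagonal torus of $H_1$, and $\chi_j$ its character of weight $j$. The ordinary part of $\Pi$ for the first factor is admissible \cite{Em2}, so its dual $M$ is finitely generated over $\Lambda(T_1\times H_1)$. By Hida's control theorem \cite{Hi}, its $\chi_j$-eigenspace is the ordinary part of $\Pi_j$. So $M$ is torsion by \eqref{torsion}, and it is a quotient of a finite sum of modules $\Lambda/\Lambda f$ with $f\ne0$.

Let $f_j\in\Lambda(H_1)$ be the specialization of $f$ at $\chi_j$. The number of ordinary forms of weight $k$ is at most the sum of the coranks of the $f_k$ on $V_k$. We have $f_j\neq0$ for all but finitely many $j\in\ZZ_p$. Fix such a $j$. By \eqref{inject}, for all $k$ close to $j$ in $\ZZ_p$, a fixed scalar multiple of $f_k$ lies in $\U^\circ_{0,k}$ and has nonzero reduction, of degree $a$ independent of $k$.

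We now repeat the argument of \cite[\S3]{Fu}. The elements of degree at most $k$ in $\U^\circ_{0,k}$ form a lattice of rank $(k+1)^2$, which maps isomorphically onto the image of $\U^\circ_{0,k}$ in $\End V_k$. Since the reduction is a domain, the left ideal generated by $f_k$ in $\End V_k$ has dimension at least $(k+1-a)^2$ when $k\ge a$. So $f_k$ has corank at most $2a$.

By compactness, the number of ordinary forms in each weight is bounded outside any neighbourhood of the exceptional $j$. The lemma follows from \eqref{linear}.
\end{proof}

We discard the ordinary forms. Next we recall the results of Pa\v sk\=unas \cite[\S1.1]{Pas}, as extended to products of copies of $G$ in \cite[Appendix B]{GN} and \cite[\S3.4]{Pan1}. The representation $\Pi$ is a finite direct sum indexed by blocks. Shrinking $S$, we replace $\Pi$ by one summand. Then the following hold.
\begin{itemize}
\item The centre of the block gives an action of $R=R_1\widehat\otimes R_2$ on $\Pi$. Here $R_i$ is a universal ring of two-dimensional pseudorepresentations of $G_{\QQ_p}$ with fixed determinant.
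\item Since $\Pi$ is admissible, it corresponds to a finitely generated $R$-module $\mathbf m$. For a point $y=(y_1,y_2)$ of the generic fibre of $R$, the eigenspace $\Pi[y]$ has length at most $\dim\mathbf m(y)$. It is nonzero exactly when $y$ lies in the support $\mathfrak X$ of $\mathbf m$.
\item If $\rho_{y_1}$ and $\rho_{y_2}$ are absolutely irreducible, then after an extension of scalars $\Pi[y]$ is a sum of copies of $\Pi(\rho_{y_1})\widehat\otimes\Pi(\rho_{y_2})$. Here $\Pi(\cdot)$ is the $p$-adic Langlands correspondence.
\end{itemize}

\begin{lem}\label{countable}
Fix $k\ge1$. There are only countably many $y\in\mathfrak X(\overline\QQ_p)$ such that both $\rho_{y_i}$ are irreducible, one of them is $k$-crystalline, and the Sen weights of the other differ by $\pm(k+1)$.
\end{lem}

\begin{proof}
(Compare \cite{DPS}.) Suppose there are uncountably many. By symmetry, and after enlarging $E$, we may assume that they are all defined over $E$ and have $\rho_{y_1}$ $k$-crystalline. Then $\Hom_{H_1}(V_k,\Pi(\rho_{y_1}))\ne0$ \cite{BB,Co}, so $\Pi_k[y]$ contains $\Pi(\rho_{y_2})$. These subspaces are linearly independent. Hence $\Pi_k^*$ surjects onto every finite direct sum of the modules $\Pi(\rho_{y_2})^*$.

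The locally analytic vectors of $\Pi(\rho_{y_2})$ are dense \cite{ST}, and they have the infinitesimal character of $V_k$ \cite{Do}. So $\U_{n,k}\otimes_{\Lambda(H_{n+1})}\Pi(\rho_{y_2})^*\neq0$ for some $n$, and one $n$ works for infinitely many $y$. For this $n$, the module $M=\U_{n,k}\otimes\Pi_k^*$ has quotients which are direct sums of arbitrarily many nonzero modules.

By \eqref{torsion} and \eqref{inject}, $M$ is a quotient of a finite sum of modules $\U_{n,k}/\U_{n,k}f$ with $f\ne0$. So it has a lattice whose reduction has at most linear growth, say with multiplicity $a$. Each infinite-dimensional summand of a quotient contributes at least $1$ to this multiplicity, so there are at most $a$ of them. Each finite-dimensional summand maps onto $V_k$, so there are at most $\dim\Hom(M,V_k)<\infty$ of them. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{Y}}
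Let $\pi\in S$. It is not ordinary, and its Satake parameters are distinct by \eqref{generic}. By \cite{BB}, the universal unitary completion of its locally algebraic representation at $\p$ is $\Pi(\rho)$. Here $\rho$ is irreducible and $k$-crystalline, with Frobenius eigenvalues proportional to the Satake parameters. The same holds at $\pb$. So $\pi$ defines a point $y_\pi\in\mathfrak X$. Distinct forms are separated by the Hecke operators away from $p$, so at most $\dim\mathbf m(y)=O(1)$ of them give the same point $y$.

The points $y_\pi$ lie in one affinoid (compare \cite{Pan2}). To see this, let $\Pi^\circ$ be the unit ball, and let $f$ run through generators of the maximal ideal of $R$. Some power $f^N$ kills the finite module $(\Pi^\circ/p)^{H_1\times H_1}$. The group $H_1\times H_1$ acts trivially modulo $p$ on the standard lattice $\mathcal V\subset V_k\otimes V_k$. So $f^N/p$ preserves $\Hom_{H_1\times H_1}(\mathcal V,\Pi^\circ)$, and $|f(y_\pi)|^N\le|p|$.

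Take the Zariski closure of the $y_\pi$ in this affinoid, and let $Z$ be an irreducible component containing a thick subset. By \cite[Lemma 7.8.11]{BC}, there is a finite surjection $Y\to Z$, with $Y$ normal and irreducible, over which both pseudorepresentations come from torsion-free coherent modules $\rho_i$. These are locally free outside codimension two, so their Sen polynomials extend to $Y$.

Lift the $y_\pi\in Z$ to points $z_\pi\in Y$. The lifts are Zariski dense, so the two Sen polynomials have the same discriminant. Enlarging the cover, we write this discriminant as $\lambda^2$.

Choose $z_\pi$ in the locally free locus. Near $\rho_{1,z_\pi}$ the generic fibre of $R_1$ is smooth of dimension three, and its $k$-crystalline locus is a smooth closed curve \cite{Kis}. So the preimage of this curve in $Y$ has codimension at most two at $z_\pi$. By Lemma \ref{countable} it has dimension zero there. Hence $\dim Y\le2$. If $Y$ were a curve, the nonconstant function $\lambda$ would have fibres of bounded size over $\ZZ_p$, and our set would be thin. So $\dim Y=2$.

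Outside finitely many fibres, $\lambda$ is now smooth and both $\rho_i$ are locally free. We remove small neighbourhoods of these fibres, which leaves a thick set by \eqref{linear}. After shrinking $S$ and possibly changing the sign of $\lambda$, we have $\lambda(z_\pi)=k+1$. This proves (1) and (2).

Finally, the $k$-crystalline locus represents the $k$-crystalline condition on Artinian points \cite{Kis}. If (3) failed, this locus would contain a neighbourhood of $z_\pi$ in the curve $\lambda=k+1$. That contradicts Lemma \ref{countable}. \qed

\section{Definition and elementary properties of the differential systems}\label{systems}

\subsection{The systems}
Put $\theta=T\,d/dT$. A \emph{system} over an affinoid $U$ and a closed annulus $\A$ is an operator $\theta+\Theta$ with $\Theta\in\mathfrak{sl}_2(\OO(U\times\A))$. Two systems are \emph{equivalent} if one matrix is the trace-free part of $g^{-1}\Theta g+g^{-1}\theta g$, where $\Theta$ is the other matrix and $g\in\GL_2(\OO(U\times\A))$. A system is \emph{constant} if $\Theta$ does not involve $T$, and \emph{trivial} if it is equivalent to $\theta$.

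For $A\in\mathfrak{sl}_2$ put $\disc A=-4\det A$. The eigenvalues of $\ad A$ are $0,\pm\sqrt{\disc A}$. After rescaling $T$ over $\CC_p$, an annulus takes the form $p^{-w}\le|T|\le p^w$. We call $w$ its \emph{width} and write $\|\cdot\|_w$ for the supremum norm on it.

Let $\rho$ be one of $\rho_1,\rho_2$. Its $(\varphi,\Gamma)$-module $\DD$ is a vector bundle on $Y\times\{\varrho_0\le|T|<1\}$, and its formation commutes with base change \cite[\S2.2]{KPX}. Let $t$ be the $p$-adic logarithm of $1+T$, and let $\nabla$ be the infinitesimal action of the cyclotomic Galois group. Then $\nabla\otimes dt/t$ is a connection on $\DD$ with poles at the zeros of $t$.

Fix a large $n_0$. Fix a closed annulus $\A$ strictly between the circles containing the points $\zeta-1$ with $\zeta$ of order $p^{n_0}$ and of order $p^{n_0+1}$. In a local basis of $\DD$ over $\A$, the trace-free part of the connection is a system. It does not change when $\rho$ is twisted by a character.

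We recall two facts from \cite{Be}. For a crystalline representation, $D_{\rm cris}$ is a space of horizontal sections which freely generates $\DD[1/t]$. Moreover, for $\zeta$ of order $p^n$, localization at $\zeta-1$ followed by $\varphi^{-n}$ on $D_{\rm cris}$ identifies the completion of $\DD$ with $\mathrm{Fil}^0(\QQ_p(\zeta)((t))\otimes D_{\rm cris})$. By the Frobenius structure, these facts hold on the whole annulus of definition.

\begin{lem}\label{height}
At a classical point of weight $k$ the system is trivial. The equation $\theta\eta+[\Theta,\eta]=0$ has a nonzero nilpotent solution $\eta$ whose Gauss norms on any two circles in $\A$ differ by a factor $p^{O(k)}$. The implied constant does not depend on the point.
\end{lem}

\begin{proof}
Triviality follows from the first fact above. Let $\eta\in\End^0D_{\rm cris}$ be an eigenvector of $\varphi$ with eigenvalue $\alpha/\beta$. It is nilpotent. The section $t^{k+1}\eta$ lies in $\End^0\DD$, and it is an eigenvector of $\varphi$ whose eigenvalue has valuation $O(k)$.

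Embed $\End^0\DD$ as a summand of a free module over $Y$ times a fixed closed annulus. Choose this annulus to contain a full period $[\varrho,\varrho^{1/p}]$ on each side of $\A$. Let $f(\varrho)$ be the logarithm of the norm of $t^{k+1}\eta$ at radius $\varrho$. It is convex in $\log\varrho$. Since $\varphi^*\DD\cong\DD$, we have $f(\varrho^{1/p})-f(\varrho)=O(k)$ uniformly on $Y$. So the slopes of $f$ on $\A$ are $O(k)$. The same is true of $\log|t^{k+1}|$.
\end{proof}

\subsection{The system near a classical point}
The next proposition recovers $\tau$ from the system. Put $\mu=p^{n_0}(p-1)$.

\begin{prop}\label{tangent}
Let $z$ be a classical point of weight $k$, and put
\[
l=\lambda-k-1,\qquad e=(p+1)^2-p(\alpha+\beta)^2/\alpha\beta .
\]
Suppose that, over the formal neighbourhood of $z$ and a subannulus of $\A$, the system is equivalent to a constant system $\theta+\widehat A$ with $\widehat A(z)=0$. Let $\hat q=\disc\widehat A$. Then:
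\begin{enumerate}
\item The restriction of $\hat q$ to the curve $l=0$ is not zero.
\item The quadratic part of $\hat q$ is $\delta^2+\mu^2l^2/e$ for some linear form $\delta$ over $\CC_p$.
\end{enumerate}
\end{prop}

\begin{proof}
Twist $\rho$ by $\langle\chi\rangle^{k/2}$ and restrict it to a smooth formal curve through $z$, with parameter $x$. Suppose it is crystalline modulo $x^r$, where $r\ge1$. The crystalline deformation functor is smooth. So we may compare $\rho$ modulo $x^{r+1}$ with a crystalline lift $\rho'$ of $\rho$ modulo $x^r$ having the same determinant. Their difference is a class $\xi\in H^1(G_{\QQ_p},\ad^0\rho_z)$.

Identify the underlying modules of the two $(\varphi,\Gamma)$-modules. Then $\nabla=\nabla'+x^ru$ and $\varphi=(1+x^ru')\varphi'$, with $u,u'\in\End^0\DD_z$. Commutation gives $\varphi(u)-u=\nabla(u')$.

Let $\mathfrak d=\End^0D_{\rm cris}(\rho_z)$, with Frobenius $\Phi$. Then $\omega=u\,dt/t$ is a meromorphic $\mathfrak d$-valued form, and
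\[
\Phi\varphi^*\omega-\omega=du'.
\]
Let $a\in\mathfrak d$ be the residue of $\omega$ on $\A$. The map $T\mapsto(1+T)^p-1$ has degree $p$, so the residue of $\omega$ on $\varphi^{-1}(\A)$ is $p\Phi a$. The poles between these two annuli are the $\mu$ conjugate points $\zeta-1$ with $\zeta$ of order $p^{n_0+1}$. The residue theorem gives
\begin{equation}\label{residue}
(p\Phi-1)a=\Phi^{n_0+1}b,\qquad b\in\mathrm{Fil}^0\mathfrak d .
\end{equation}
Here $b$ is the trace from $\QQ_p(\zeta)$ of the coefficient of $t^0$ in the localization of $u$.

Up to sign, $b/\mu$ is the dual exponential of $\xi$. So $b=0$ exactly when $\xi\in H^1_g$, and $H^1_g=H^1_f$ because $\alpha/\beta\ne p^{\pm1}$ \cite{BK}. The Sen operator is $\nabla$ modulo $t$, so the eigenvalues of $b/\mu$ are the variations of the Sen weights. Thus $\disc b=\mu^2l_r^2$, where $l_r$ is the coefficient of $x^r$ in $l$.

Choose an eigenbasis of $D_{\rm cris}$. Since $\rho_z$ is irreducible, we may scale it so that the Hodge line is spanned by $(1,1)$. Write $b=\left(\begin{smallmatrix}b_0&b_+\\b_-&-b_0\end{smallmatrix}\right)$. We have $(p\alpha/\beta-1)(p\beta/\alpha-1)=e$, so \eqref{residue} gives
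\begin{equation}\label{disca}
\disc a=\frac{4b_0^2}{(p-1)^2}+\frac{4b_+b_-}{e}
=4\Big(\frac1{(p-1)^2}-\frac1e\Big)b_0^2+\frac{\mu^2l_r^2}{e}.
\end{equation}
By \eqref{generic}, $e$ is neither $0$ nor $(p-1)^2$.

In a horizontal basis for $\rho'$, the connection is $d+x^r\omega$. An equivalence between two systems which vanish modulo $x^j$ is, up to a scalar, constant modulo $x^j$. Apart from a constant conjugation, it changes the coefficient of $x^j$ by a term $\theta g_j$, and this has no constant term. By induction on $j$ we get $\widehat A\equiv x^ra\pmod{x^{r+1}}$, up to conjugation. So
\[
\hat q=(\disc a)\,x^{2r}+O(x^{2r+1}).
\]

Taking $r=1$ proves (2), because $b_0$ is linear in the tangent vector. For (1), use the curve $l=0$ and take $r$ maximal, which is possible by Proposition \ref{Y}(3). Then $b$ is nonzero and nilpotent, and it kills $(1,1)$. So $b_0\ne0$, and $\disc a\ne0$ by \eqref{disca}.
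\end{proof}

\subsection{Almost constant coefficients}
Given a large integer $L_0$ and a rational number $w_0$ with $4/L_0\le w_0\le1$, put
\[
L_{s+1}=L_s^2,\quad\kappa_s=p^{-L_s},\quad\e_s=\kappa_{s+1}^{1/2},\quad N_s=L_s^5,\quad w_{s+1}=w_s-1/L_s .
\]
Then $w_\infty=\lim w_s\ge w_0/2$. Note that $\kappa_s$ is eventually smaller than any fixed power of $1/N_s$, and that $\e_s=\kappa_s^{L_s/2}$. We say that a system is \emph{at stage $s$} if it has the form
\[
\theta+A_s+F_s,\qquad A_s\text{ constant},\quad|A_s|\le1,\quad\|F_s\|_{w_s}\le\kappa_{s+1}.
\]
We then write $q_s=\disc A_s$. From now on all analytic spaces are Berkovich spaces over $\CC_p$.

\begin{prop}\label{almost}
Let $z\in Y$ lie in the closure of the classical points. There is an affinoid domain $U\subset Y$, containing all classical points sufficiently near $z$, over which each of the two systems is equivalent on some subannulus to a system at stage $0$. We may take $L_0$ arbitrarily large, and the same for both.
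\end{prop}

\begin{proof}
The ring of functions on a closed annulus over a complete field is a principal ideal domain. So $\DD$ is free over $\{z\}\times\A$, and hence over a neighbourhood of $z$ times $\A$. Let $e_1,e_2$ be a basis, and let $\partial=\theta+\Theta$ be the system.

At a classical point the system is trivial. As $p$ is odd, its solutions converge on all generic discs. The bound of Dwork and Robba \cite{DR} in rank two then says that the operator $\binom{\partial}{j}$ has norm at most $Cj$ for $j\ge1$. The constant $C$ depends only on the norm of $\Theta$. By continuity the same bound holds at $z$. We now work over the residue field of $z$.

Let $n$ be large. For $\zeta^{p^n}=1$, the series $\zeta^\partial=\sum_j(\zeta-1)^j\binom\partial j$ converges and has norm $O(p^n)$. It defines an action of these roots of unity which commutes with $\partial$ and is semilinear over $T\mapsto\zeta T$. The projectors $P_a=p^{-n}\sum_\zeta\zeta^{-a}\zeta^\partial$ have norm $p^{O(n)}$ and sum to $1$. So for some $a,b$, the determinant of $f_1=P_ae_1$ and $f_2=P_be_2$ has norm at least $1$ on the middle circle of $\A$. Its norm is at most $p^{O(n)}$ everywhere.

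By convexity, this determinant has norm at least $p^{-O(n)}$ on every circle, and it has $O(n)$ zeros in the middle half of $\A$. So it has no zeros on some subannulus of width $2c/n$, where $c>0$ is independent of $n$. Recentre $T$ on this subannulus. There $f_1,f_2$ is a basis, in which the matrix of $\partial$ has norm $p^{O(n)}$. Its diagonal entries involve only $T^j$ with $p^n\mid j$. Its other two entries involve only $T^j$ with $j\equiv m$ and $j\equiv-m\pmod{p^n}$ respectively, where $m\equiv a-b$ and $|m|_\infty<p^n/2$.

If $|m|_\infty\le p^{n/2}$, replace $f_2$ by $T^mf_2$. In either case the matrix becomes $A+F$, where $A$ is constant, $|A|\le p^{O(n)}$, and $\|F\|_{c/n}\le p^{-p^{n/3}}$. Approximate the change of basis by one defined near $z$. The same bounds, with slightly worse constants, then hold on a neighbourhood of $z$.

It remains to arrange $|A|\le1$. This holds near $z$ if $|A(z)|<1$. Otherwise choose a constant vector $v$ of norm one with $|v\wedge A(z)v|=|A(z)|$. In the basis $v,Av$ the constant term is $\left(\begin{smallmatrix}0&q/4\\1&0\end{smallmatrix}\right)$, and $F$ has grown by a factor $p^{O(n)}$. At a point with $|q|>1$, diagonalizing $A$ shows that $\partial$ has spectral norm $|q|^{1/2}>1$. This is impossible at a classical point. So we may restrict to $|q|\le1$. Now take $L_0=n^2$ and $w_0=c/n$, with the same $n$ and $c$ for both systems.
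\end{proof}

\section{The Floquet exponent}\label{kam}

In this section $U$ is a smooth affinoid carrying a system at stage $0$.

\subsection{The iteration}

\begin{lem}\label{step}
Consider a system at stage $s$ over a reduced affinoid.
\begin{enumerate}
\item Suppose $|q_s-m^2|\ge\kappa_s$ everywhere, for all $1\le m\le N_s$. Then some $g$ with $\|g-1\|_{w_s}\le\e_s$ brings the system to stage $s+1$, and $|A_{s+1}-A_s|\le\e_s$.
\item Suppose $|q_s-m^2|\le\kappa_s$ everywhere, for some $1\le m\le N_s$. Then some $g$ with $\|g\|_{w_s}\|g^{-1}\|_{w_s}\le p^{4m}$ brings the system to stage $s+1$, and
\[
|q_{s+1}-(\sqrt{q_s}-m)^2|\le\e_s,
\]
where $\sqrt{q_s}$ is the square root close to $m$.
\end{enumerate}
Both constructions commute with restriction.
\end{lem}

\begin{proof}
Let $\mathcal L=\theta+\ad A_s$. Suppose $P$ is a projection which commutes with $\mathcal L$, such that $P$ and $\mathcal L^{-1}P$ have norm at most $\kappa_s^{-2}$. For trace-free $Z$, the matrix $g=1+Z$ changes $F_s$ into $F_s+\mathcal LZ+\mathcal N(Z)$. Here $\mathcal N(0)=0$. Since $\theta$ has norm one, $\mathcal N$ has Lipschitz constant at most $\kappa_s^{-2}\kappa_{s+1}$ on the ball of that radius. So the equation
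\[
Z=-\mathcal L^{-1}P(F_s+\mathcal N(Z))
\]
has a unique solution in this ball. The new perturbation $F'$ satisfies $PF'=0$ and $\|F'\|_{w_s}\le\kappa_s^{-2}\kappa_{s+1}$.

(1) Let $P$ project onto the terms $T^n$ with $0<|n|_\infty\le N_s$. This is allowed because $n+\ad A_s$ has determinant $n(n^2-q_s)$. Add the constant term of $F'$ to $A_s$. On width $w_{s+1}$, the remaining terms have norm at most $p^{-N_s/L_s}=\kappa_{s+2}$.

(2) Put $\nu=\sqrt{q_s}$, so that $|\nu-m|\le\kappa_sN_s$. The projectors $P_\pm=\frac12\pm A_s/\nu$ have norm at most $m$. They split $\mathfrak{sl}_2$ into the eigenspaces $\mathfrak g_0,\mathfrak g_\pm$ of $\ad A_s$, with eigenvalues $0,\pm\nu$. Let $P$ project onto all the terms with $|n|_\infty\le N_s^2$ other than $\mathfrak g_0$, $T^{-m}\mathfrak g_+$ and $T^m\mathfrak g_-$. On these terms the eigenvalues of $\mathcal L$ have absolute value at least $1/(2N_s^2)$, so this choice is allowed.

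After $1+Z$, apply the matrix $P_++T^mP_-$. It makes the three excepted terms constant, and it replaces $A_s$ by $(1-m/\nu)A_s$. On width $w_{s+1}$, the remaining terms have norm at most $p^{4N_s-N_s^2/L_s}\le\kappa_{s+2}$.
\end{proof}

Let $\square$ be the set of squares of integers. Put $\Sigma_0=U$. Given the system at stage $s$ over $\Sigma_s$, define affinoids
\[
\Sigma_{s+1}=\{\dist(q_s,\square)\le\kappa_s\}\subset\Sigma_s,\qquad
\Omega_s=\{\dist(q_s,\square)\ge\kappa_s\}\subset\Sigma_s .
\]
The first is a finite disjoint union of \emph{pieces} $\{|q_s-b^2|\le\kappa_s\}$. If $b$ can be taken to be an integer $m$ with $1\le m\le N_s$, then $m$ is unique. We say that the piece and its points have the \emph{resonance} $m$ at stage $s$. Apply Lemma \ref{step}(2) on the resonant pieces and Lemma \ref{step}(1) on the others. This gives a system at stage $s+1$ over $\Sigma_{s+1}$. Put
\[
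\Sigma=\bigcap_s\Sigma_s,\qquad\Omega=U\smallsetminus\Sigma .
\]

We record four consequences of the construction.
\begin{enumerate}
\item[(a)] On each piece, $|q_{s+1}-\psi(q_s)|\le\e_s$. Here $\psi$ maps the disc $|q-b^2|\le\kappa_s$ onto a disc of radius at least $\kappa_s^2$. It has degree two on resonant pieces and is the identity on the others.
\item[(b)] At a point of $\Sigma$ we have $\dist(q_s,\square)\le\e_s^{1/2}<\kappa_s$. This follows from Lemma \ref{step} and $\dist(q_{s+1},\square)\le\kappa_{s+1}$. Hence $\Omega=\bigcup_s\Omega_s$.
\item[(c)] If the first resonance of a point at a stage $\ge s$ is $m$, then $|q_s-m^2|\le\kappa_s$. In particular, this resonance occurs at the first stage $s'\ge s$ with $N_{s'}\ge m$.
\item[(d)] If a point is resonant at stage $s$ and its next resonance is $m$, then $|m|\le\kappa_s^{1/2}$. This follows from (c) and $|q_{s+1}|\le\kappa_s^2N_s^2$.
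\end{enumerate}

On $\Omega_s$ we can apply Lemma \ref{step}(1) at every stage from $s$ on. The transformations converge on width $w_\infty$. So the system becomes constant, and its discriminant $q$ is a unit with $|q-q_s|\le\e_s$. We call $\sqrt q$ the \emph{Floquet exponent}.

The exponent is well defined up to sign and up to adding an integer. Indeed, suppose that $g$ takes $\theta+A$ to $\theta+A'$, and write $\mathrm{Ad}(g)=\sum g_nT^n$. Then $(n+\ad A)g_n=g_n\ad A'$, so $\ad A$ and $\ad A'$ have the same eigenvalues modulo $\ZZ$. Consequently, if $U$ is a bidisc with coordinates $(\lambda,x)$, then
\begin{equation}\label{phi}
\phi=(\partial_xq)^2/q=4(\partial_x\sqrt q)^2
\end{equation}
is a well-defined analytic function on $\Omega$.

\subsection{Restriction to curves}

\begin{lem}\label{curve}
Let $C\subset U$ be a smooth connected affinoid curve which is not contained in $\Sigma$. Then $C\cap\Sigma$ consists of $\CC_p$-points. In particular, $C\cap\Omega$ is connected.
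\end{lem}

\begin{proof}
Follow an arc from a point of $C\cap\Omega$ to a point of $C\cap\Sigma$, and let $\xi$ be its first point in $\Sigma$. The $\CC_p$-points are ends of $C$, so it is enough to show that $\xi$ is one.

Near $\xi$ the arc is the skeleton of an annulus, or a decreasing family of discs. Parametrize it by the logarithm $y$ of the radius, decreasing towards $\xi$. We must show that $y\to-\infty$.

Choose $b_s\in\ZZ$ with $|q_s(\xi)-b_s^2|<\kappa_s$, and put $f_s=\log|q_s-b_s^2|$. By induction and the maximum principle, $\Sigma_s$ contains the part of the annulus or disc with $y\le y_s$, where we take $y_s>y(\xi)$ maximal. The function $f_s$ is convex there. For large $s$, the point $y_s$ is interior to the arc, $y_{s+1}<y_s$ by (a), and $f_s(y_{s+1})=-L_s$.

Let $d_s$ be the left slope of $f_s$ at $y_{s+1}$. In (a), the function $\psi-b_{s+1}^2$ is a unit times at most two linear factors. So at $y_{s+1}$ the function $f_{s+1}$ has value at least $-2L_s$ and left slope at most $2d_s$. Convexity gives
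\[
d_{s+1}\le2d_s,\qquad L_{s+1}-2L_s\le2d_s(y_{s+1}-y_{s+2}).
\]
Since $L_s$ grows faster than $2^s$, we get $y_s\to-\infty$.
\end{proof}

Now let $D\subset U$ be a closed disc, of radius one in its own coordinate, which meets $\Sigma$ but is not contained in it. Let $s_0$ be the last stage with $D\subset\Sigma_{s_0}$. Then $q_{s_0}$ maps $D$ onto a disc of radius greater than $\kappa_{s_0}$, with some degree $d$. For $s\ge s_0$, the set $D\cap\Sigma_{s+1}$ is a finite union of closed discs. We call them the \emph{cells} of stage $s$. A \emph{history} is a list of resonances together with their stages, all at least $s_0$.

\begin{lem}\label{cells}\leavevmode
\begin{enumerate}
\item For $s>s_0$, each cell of stage $s$ has radius at most $(\kappa_s/\kappa_{s-1}^2)^{1/(2^sd)}$.
\item A history of length $r$ whose last resonance is at stage $s$ belongs to at most $2^rd$ cells of stage $s$. At most $2^rd$ points of $D\cap\Sigma$ have a given complete history of length $r$ and satisfy $\lim q_u=0$.
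\item The sum of $2^r$ over all histories supported in stages $\le s$ is at most $N_s^3$.
\item The points with infinitely many resonances can be covered by discs whose radii have arbitrarily small sum.
\end{enumerate}
\end{lem}

\begin{proof}
Define the degree of a cell of stage $s$ to be the degree of $q_s$ on it. By (a), $q_{s+1}$ has the same degree on this cell if it is nonresonant, and twice that degree otherwise. This also bounds the total degree of the cells of stage $s+1$ which lie in it and over one given disc.

Thus on a cell of stage $s-1$, the function $q_s$ has degree at most $2^sd$ and image of radius at least $\kappa_{s-1}^2$. This gives (1).

By (c), the history determines which disc of radius $\kappa_u$ contains $q_u$, at each stage $u$ up to its last resonance. If there are no more resonances and $\lim q_u=0$, then all the later discs are centred at $0$. So at each stage at most $2^rd$ cells are possible. With (1), this gives (2).

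The sum in (3) is at most $\prod_{u\le s}(1+2N_u)\le N_s^3$. So there are at most $dN_s^3$ resonant cells of stage $s$. By (1), the sum of their radii over all $s$ converges. This gives (4).
\end{proof}

\subsection{Taylor expansions}
In this subsection and the next, $U$ is a bidisc with coordinates $(\lambda,x)$, and distances are scaled so that it has radius one. Put $r_s=\kappa_0\cdots\kappa_{s-1}\ge\kappa_{s-1}^2$.

Let $z$ be a $\CC_p$-point of $\Sigma$. By induction and Cauchy's estimate, the bidisc $B(z,r_s)$ lies in $\Sigma_s$. If $z$ is not resonant at stage $s$, then $|q_{s+1}-q_s|\le\e_s$ on $B(z,r_{s+1})$. We also have
\begin{equation}\label{small}
\e_s\le r_{s+1}^{L_s/4}.
\end{equation}

For $\sigma\le v\le\infty$, let $\Sigma^{\sigma,v}$ be the set of $\CC_p$-points of $\Sigma$ with no resonance at the stages $\sigma\le s<v$. Let $z\in\Sigma^{\sigma,\infty}$. By \eqref{small}, the Taylor coefficients at $z$ of the $A_s$ and of the successive transformations converge. So over the formal neighbourhood of $z$ the system is equivalent to a constant one, with discriminant $\hat q_z=\lim q_s$. We write $q_\infty(z)$ and $dq_\infty(z)$ for its constant and linear terms. Note that $q_\infty(z)$ is a square in $\ZZ_p$.

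\begin{lem}\label{taylor}
Fix $\sigma$ and $j\ge1$. For $z\in\Sigma^{\sigma,v}$, let $P_z$ be the Taylor polynomial of degree $j$ of $q_v$ at $z$. Let $y$ be a $\CC_p$-point and put $r=|y-z|$. The following estimates are uniform in $y$, $z$ and $v$.
\begin{enumerate}
\item The coefficients of $P_z$ are bounded. If $y\in\Sigma^{\sigma,v}$, then
\[
q_v(y)=P_z(y)+O(r^{j+1}),\qquad dq_v(y)=dP_z(y)+O(r^j).
\]
\item Let $v=\infty$. Suppose that $r>0$ is sufficiently small and that
\[
\dist(P_z(y),\ZZ_p)\ge\max\big(r^{j+1/2},\ p^{-1}|P_z(y)-P_z(z)|\big).
\]
Then $y\in\Omega$, and the same two estimates hold for the discriminant $q$ of a constant form of the system near $y$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $0<r\le r_\sigma$. Let $u\le v$ be maximal with $r\le r_u$. On $B(z,r)$ write $q_u=q_\sigma+\sum_{\sigma\le s<u}(q_{s+1}-q_s)$. The Taylor remainder of the term of index $s$ is at most $\e_s(r/r_{s+1})^{j+1}$. By \eqref{small} this is $O(r^{j+1})$. The coefficients are bounded in the same way.

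If $u<v$, then $r>r_{u+1}$. At a point of $\Sigma^{\sigma,v}$, the Taylor coefficients of $q_v-q_u$ of degree at most $j$ are bounded by $\max_{s\ge u}\e_sr_{s+1}^{-j}=O(r^{j+1})$. This proves (1). It also shows that $q_u=P_z+O(r^{j+1})$ on $B(z,r)$.

For (2), put $\delta=\dist(P_z(y),\ZZ_p)$ and $B=B(y,r^{j+1})$. Let $u'\ge u$ be the first stage with $\kappa_{u'}\le\delta$. The number $|P_z(y)-P_z(z)|$ is either equal to $\delta$, or is an integral power of $p$ not exceeding $p\delta$. So it is at most $\kappa_s$ for $u\le s<u'$.

By induction, $B$ lies in the same nonresonant piece as $z$ at each of these stages. Then $\dist(q_{u'},\ZZ_p)=\delta$ on $B$, so $B\subset\Omega_{u'}$ and $|q-q_u|\le\e_u$ on $B$. As $\e_u\le r^{L_u/4}$ and $u\to\infty$ when $r\to0$, Cauchy's estimate finishes the proof.
\end{proof}

\begin{cor}\label{critical}
Let $D\subset U$ be a horizontal or vertical disc which is not contained in $\Sigma$. Then $q_\infty$ and its derivative $q_\infty'$ along $D$ have only finitely many zeros on $D\cap\Sigma^{\sigma,\infty}$.
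\end{cor}

\begin{proof}
The set $D\cap\Sigma^{\sigma,\infty}$ is compact by Lemma \ref{curve}. By Lemma \ref{taylor}(1), it is enough to show that $\hat q_z|_D$ is nonconstant at each of its points $z$.

On the cell of stage $s-1$ containing $z$, the function $q_s$ has degree at most $d'=2^\sigma d$ and image of radius at least $\kappa_{s-1}^2$. So one of its Taylor coefficients of degree $1,\dots,d'$ has absolute value at least $\kappa_{s-1}^2$. For large $s$, the later corrections to that coefficient are at most $\e_sr_{s+1}^{-d'}$, which is smaller.
\end{proof}

\subsection{A uniqueness theorem}
Suppose that the bidisc $U$ carries two systems, distinguished by superscripts. They are allowed to coincide.

\begin{prop}\label{privalov}
Let $D\subset U$ be a horizontal or vertical disc contained in neither $\Sigma^{(i)}$. Let $\Xi\subset D$ be a compact set which lies in $\Sigma^{\sigma,\infty}$ for both systems. Assume that:
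\begin{enumerate}
\item on $\Xi$, the functions $q^{(i)}_\infty$ and their derivatives along $D$ do not vanish, and the ratio of the two derivatives lies in $\QQ_p$;
\item the set $q_\infty^{(1)}(\Xi)\subset\ZZ_p$ has positive measure;
\item for some constants $a_1,a_2$, we have $\sum_ia_i(\partial_xq^{(i)}_\infty)^2/q^{(i)}_\infty=0$ on $\Xi$.
\end{enumerate}
Then $F=a_1\phi^{(1)}+a_2\phi^{(2)}$ vanishes on $D\cap\Omega^{(1)}\cap\Omega^{(2)}$.
\end{prop}

\begin{proof}
Suppose not. The domain of $F$ in $D$ is connected by Lemma \ref{curve}. So $F$ is nonzero at the Gauss point of every subdisc.

Write $q=q_\infty^{(1)}$. By Lemma \ref{taylor}(1), we may replace $\Xi$ by a small part of it on which $|q'|=\gamma$ is constant and $|q(y)-q(z)|=\gamma|y-z|$. By the Lebesgue density theorem, we may also assume that $q(\Xi)$ lies in a very small ball $v_0\subset\ZZ_p$ and fills more than $9/10$ of it. Regard the balls of $\QQ_p$ as the vertices of the Bruhat--Tits tree.

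For $z\in\Xi$ and $n$ large, associate to the ball $v=q(z)+p^n\ZZ_p$ the disc $B_v\subset D$ with centre $z$ and radius $p^{-n}/\gamma$. Associate to its $p$ children the discs of radius $p^{-n-1}/\gamma$ with centres $z+ap^n/q'(z)$, $0\le a<p$. By Lemma \ref{taylor}(1), these assignments are consistent and do not depend on $z$.

Let $P_z$ be the linear Taylor polynomial of $q$, and consider the affinoid
\[
\{y\in B_v:\ \dist(P_z(y),\ZZ_p)\ge p^{-n-1}\}.
\]
It contains the Gauss points of $B_v$ and of its children, the annuli between them, and all the other residue discs of $B_v$. By (1), Lemma \ref{taylor}(2) applies on it to both systems, with $j=1$. So $F$ is analytic there, and $|F|=O(p^{-n})$ by (3).

Let $f(v)$ be the value of $\log|F|$ at the Gauss point of $B_v$. Suppose $v\subset v_0$ meets $q(\Xi)$. The slopes of $\log|F|$ at this Gauss point sum to zero. They are nonpositive in all directions other than the $p+1$ directions of the tree, and $\log|F|$ is convex along the edges of the tree. So $f(v)$ is at most the average of $f$ over the neighbours of $v$.

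Let $h(v)$ be the mass of $q(\Xi)$ for the probability measure on $\mathbb P^1(\QQ_p)$ which is invariant under the stabilizer of $v$. Then $h$ is harmonic, $0\le h\le1$, and $h(v_0)>1/2$. We have $h\le1/(p+1)$ at the parent of $v_0$ and at every ball disjoint from $q(\Xi)$.

Given $M>0$, choose $n$ such that $f\le-M$ at all balls of radius $p^{-n}$ which meet $q(\Xi)$. Consider the finite set of larger balls in $v_0$ which meet $q(\Xi)$. The function $f+M(h-\frac1{p+1})$ is subharmonic on this set and nonpositive on its boundary. By the maximum principle, $f(v_0)\le-M(\frac12-\frac1{p+1})$. Since $M$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{Resonances of classical points}
We return to the systems of Proposition \ref{almost}.

\begin{prop}\label{classical}
A classical point of weight $k$ lies in $\Sigma$. It has finitely many resonances, each of them is $O(k)$, and $\lim A_s=0$ at the point. In particular, Proposition \ref{tangent} applies to $\hat q_z$.
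\end{prop}

\begin{proof}
Transport the solution $\eta$ of Lemma \ref{height} to stage $s$. Write $\eta=\sum\eta_nT^n$, normalize it by $\|\eta\|_0=1$, and put $h_s=\log\|\eta\|_{w_s}$. Then $h_0=O(k)$. A nonresonant step does not increase $h_s$, and a resonance $m$ increases it by at most $8m$.

Let $1\le M\le N_s$, and suppose that $|q_s-n^2|\ge\kappa_s$ for $1\le n<M$. We claim that
\begin{equation}\label{key}
|q_s|\le\delta:=\max(\e_s,\ p^{h_s-w_\infty M}).
\end{equation}
We may assume $\delta<1$. The differential equation gives $|(n+\ad A_s)\eta_n|\le\kappa_{s+1}$. So $|\eta_n|\le\e_s$ for $0<|n|_\infty<M$, and therefore $|\eta_n|\le\delta$ for all $n\ne0$. Hence $|\eta_0|=1$, and $|\det\eta_0|\le\delta$ because $\eta$ is nilpotent. We also have $|[A_s,\eta_0]|\le\delta$. As $p$ is odd, $A_s$ is within $\delta$ of an integral multiple of $\eta_0$. This proves \eqref{key}.

Suppose there is a resonance $m$ at stage $s$. Take $M=m$. Since $|q_s|=|m|^2\ge m^{-2}>\e_s$, we get $w_\infty m\le h_s+2\log m$. If the previous resonance was at stage $u$, then $m\ge p^{L_u/2}$ by (d). So the earlier resonances sum to at most $2N_u=O(\log^5m)$. Hence $m=O(k+\log^5m)$, and $m=O(k)$. The resonances increase by (d), so there are finitely many.

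Thus, whether the point lies in $\Sigma$ or in some $\Omega_s$, from some stage on only Lemma \ref{step}(1) is applied. Taking $M=N_s$ in \eqref{key} gives $q_s\to0$. This is impossible on $\Omega$, so the point lies in $\Sigma$. Finally, $A=\lim A_s$ is nilpotent and $\theta+A$ is trivial. The solutions of $\theta\eta+[A,\eta]=0$ are the constants commuting with $A$, and they must span $\mathfrak{sl}_2$. So $A=0$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{proof}

We identify the forms in $S$ with their classical points. This affects counts only by a bounded factor.

Let $\Acc(S)$ be the set of points of $Y$ all of whose neighbourhoods contain a thick subset of $S$. It is compact. By compactness of $Y$, every open set containing $\Acc(S)$ contains all of $S$ except for a thin set. It follows from \eqref{linear} that, whenever $S$ is thick,
\begin{equation}\label{positive}
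\lambda(\Acc(S))\subset\ZZ_p\quad\text{has positive measure.}
\end{equation}

Apply Proposition \ref{almost} at a point of $\Acc(S)$. By Kiehl's tubular neighbourhood theorem \cite[Theorem 1.18]{Kie}, a neighbourhood of a fibre of $\lambda$ in $U$ is covered by finitely many products of a disc with a curve. So after shrinking $S$ we may assume that
\[
S\subset U=D\times C,
\]
where $D$ is a disc with coordinate $\lambda$, $C$ is a smooth connected affinoid curve, and both systems are at stage $0$ over $U$. By Proposition \ref{classical}, $\Acc(S)\subset\Sigma^{(1)}\cap\Sigma^{(2)}$.

\subsection{Degenerate fibres}

\begin{lem}\label{degenerate}
For each system, the set $\Delta=\{\lambda\in D\cap\ZZ_p:\{\lambda\}\times C\subset\Sigma\}$ has measure zero.
\end{lem}

\begin{proof}
Choose a disc $B\subset C$, with coordinate $x$, such that some classical point has the form $z=(k+1,0)$. By Proposition \ref{tangent}(1), the restriction of $\hat q_z$ to the fibre is $ax^j+\cdots$, with $a\ne0$ and $j\ge2$. Choose a small $x_0\neq0$ with $|ax_0^j|\notin p^\ZZ$. By Lemma \ref{taylor}(2), the point $(k+1,x_0)$ lies in $\Omega$, and $\phi$ does not vanish there. In particular, the horizontal disc $D\times\{x_0\}$ is not contained in $\Sigma$.

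Suppose $\Delta$ has positive measure. By Lemma \ref{cells}(4) and Corollary \ref{critical}, there are $\sigma$ and a compact subset $\Xi\subset(\Delta\times\{x_0\})\cap\Sigma^{\sigma,\infty}$ of positive measure on which $q_\infty$ and $\partial_\lambda q_\infty$ do not vanish. By Lemma \ref{taylor}(1), $q_\infty$ is locally a similarity on $\Xi$. So $q_\infty(\Xi)$ has positive measure.

For $\lambda\in\Delta$, the function $q_s$ maps $\{\lambda\}\times B$ into a disc of radius $\kappa_s$. Hence $\partial_xq_\infty=0$ on $\Xi$. By Proposition \ref{privalov}, $\phi$ vanishes on $(D\times\{x_0\})\cap\Omega$. This contradicts the choice of $x_0$.
\end{proof}

By \eqref{positive} and Lemma \ref{degenerate}, some $z_0\in\Acc(S)$ lies on a fibre which is contained in neither $\Sigma^{(i)}$. By Lemma \ref{curve}, $z_0$ is a $\CC_p$-point. So we may replace $C$ by a disc $B$, with coordinate $x$.

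Shrinking $D$ around $\lambda(z_0)$, we may arrange two more things. First, for each system, the numbers $s_0$ and $d$ of Lemma \ref{cells} are the same on all the fibres $\{\lambda\}\times B$. Second, there is a subdisc $B_1\subset B$ with
\begin{equation}\label{strip}
D\times B_1\subset\Omega^{(1)}\cap\Omega^{(2)}.
\end{equation}

\subsection{Labels}
Fix one system and a large stage $\sigma$. We count the classical points of weight $k$ which have at least two resonances at stages $\ge\sigma$. Let $s\ge\sigma$ be the stage of the next-to-last resonance. By (d) and Proposition \ref{classical}, there are $O(k\kappa_s^{1/2})$ choices for the last resonance, and by (c) its stage is then determined. By Lemma \ref{cells}, the number of such points is
\[
O\Big(k\sum_{s\ge\sigma}N_s^3\kappa_s^{1/2}\Big).
\]
The sum tends to zero as $\sigma\to\infty$. We fix $\sigma$ so large that $S$ stays thick when these points are removed, for both systems.

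A remaining point has at most one resonance at stages $\ge\sigma$. Call it the \emph{label} of the point, and let the label be $0$ if there is none. By (c) and Lemma \ref{cells},
\begin{equation}\label{bounded}
\text{only $O(1)$ points have a given weight and a given label.}
\end{equation}
So we may also discard the points which have a label smaller than $\sqrt k$.

Let $v=v(k)$ be the first stage with $N_v\ge\sqrt k$, and discard finitely many weights. Each $z\in S$ of weight $k$ now lies in $\Sigma^{\sigma,v}$ for both systems. Its labels $m_1,m_2$ are $O(k)$, and by (c) they satisfy
\begin{equation}\label{label}
|q_v^{(i)}(z)-m_i^2|\le\kappa_v\le k^{-10}.
\end{equation}
It follows that $\Acc(S)\subset\Sigma^{\sigma,\infty}$ for both systems. By Lemma \ref{taylor}(1), if points of $S$ of growing weight converge to $z\in\Acc(S)$, then their values of $q_v$ and $dq_v$ converge to $q_\infty(z)$ and $dq_\infty(z)$.

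\begin{lem}\label{area}
For every thick $S'\subset S$, the image of $\Acc(S')$ under $(\lambda,q_\infty^{(1)})$ has positive measure in $\ZZ_p^2$.
\end{lem}

\begin{proof}
Suppose the image is null. Then so is its preimage under $(\lambda,m)\mapsto(\lambda,m^2)$. Choose a compact open set $\mathcal W$ of measure at most $\epsilon$ containing this preimage. By \eqref{label}, we have $(k+1,m_1)\in\mathcal W$ for all points of $S'$ outside a thin set. For large $X$, the set $\mathcal W$ contains $O(\epsilon X^2)$ integer points with both coordinates $O(X)$. By \eqref{bounded}, $S'$ has density $O(\epsilon)$. As $\epsilon$ is arbitrary, $S'$ is thin.
\end{proof}

\subsection{A rational slope}
By Lemma \ref{area}, Corollary \ref{critical} and Fubini's theorem, there is a point of $\Acc(S)$ at which $q_\infty^{(i)}$ and $\partial_xq^{(i)}_\infty$ are nonzero for $i=1,2$. Shrink $S$ to the points of large weight in a small neighbourhood of it. We keep the bidisc $D\times B$ unchanged.

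We can now choose continuous square roots $\nu_i$ of $q_v^{(i)}$, and signs for the labels, such that $\nu_i(z)=m_i+O(k^{-10})$. The absolute values $|\nu_i|$ and $|\partial_x\nu_i|$ are nonzero constants. Let $z,z'\in S$ have the same weight. Lemma \ref{taylor}(1) gives
\begin{equation}\label{chord}
m_i'-m_i=\partial_x\nu_i(z)\,(x'-x)+O(|x'-x|^2)+O(k^{-10}).
\end{equation}

Fix a large constant $M$, and choose $n$ with $k/(pM)<p^n\le k/M$. By \eqref{bounded}, all but $O(k/M)$ of the points $z$ of weight $k$ have a partner $z'$ of weight $k$ with
\[
m_1'\equiv m_1\pmod{p^n},\qquad m_1'\ne m_1 .
\]
We take $M$ so large that the points with a partner form a thick set.

For such a pair, $m_1'-m_1$ is a nonzero integer of size $O(k)$ which is divisible by $p^n$. So $|m_1'-m_1|\asymp1/k$, with constants depending on $M$. By \eqref{chord}, we have $|x'-x|\asymp|m_2'-m_2|\asymp1/k$, and
\[
\frac{\partial_x\nu_2(z)}{\partial_x\nu_1(z)}=\frac{m_2'-m_2}{m_1'-m_1}+O(1/k).
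\]
The numerator and denominator on the right are integers of size $O(k)$. They are both divisible by a power of $p$ which is $\gg k$. So the fraction has bounded height.

Shrinking $S$, we may assume that the fraction is a fixed $c\in\QQ^\times$. Passing to the limit, on $\Acc(S)$ we obtain
\[
\frac{\partial_xq_\infty^{(2)}}{\partial_xq_\infty^{(1)}}=c\,\frac{\nu_2}{\nu_1}\in\QQ_p,\qquad
\frac{(\partial_xq^{(2)}_\infty)^2}{q_\infty^{(2)}}=c^2\,\frac{(\partial_xq^{(1)}_\infty)^2}{q_\infty^{(1)}}.
\]

By Lemma \ref{area} and Fubini's theorem, Proposition \ref{privalov} applies on infinitely many fibres $\{\lambda\}\times B$. On each of them $\phi^{(2)}=c^2\phi^{(1)}$. By \eqref{strip}, this identity holds on $D\times B_1$. By Lemma \ref{curve}, it then propagates along every fibre. We conclude that
\begin{equation}\label{identity}
\phi^{(2)}=c^2\phi^{(1)}\qquad\text{on }\Omega^{(1)}\cap\Omega^{(2)}\subset D\times B.
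\end{equation}

\subsection{The linear relation}
Let $z\in S$ have large weight, and centre the coordinates $(l,x)$ at $z$. For either system, let $s$ be the stage at which the label $m$ occurs. By Lemma \ref{step}(2) and \eqref{small}, the coefficients of degree at most two of $\hat q_z$ and of $(\sqrt{q_s}-m)^2$ differ by $o(1)$ as $k\to\infty$. Hence
\[
\partial_x^2\hat q_z(z)=2\big(\partial_x\sqrt{q_s}(z)\big)^2+o(1)\ne0 .
\]
By Proposition \ref{tangent}(2), the quadratic parts of the two series $\hat q_z^{(i)}$ are therefore
\[
Q_i=a_i(x+b_il)^2+\mu^2l^2/e_i,\qquad a_i\ne0,
\]
where $e_1=(p+1)^2-p\tau_\p$ and $e_2=(p+1)^2-p\tau_{\pb}$.

Let $\zeta\in\CC_p^2$ be such that the two numbers $|Q_i(\zeta)|$ are nonzero and not in $p^\ZZ$. Such $\zeta$ are Zariski dense. For large $n$, Lemma \ref{taylor}(2) applies with $j=2$ at $y=z+p^n\zeta$; here we use a value of $\sigma$ beyond the last resonances of $z$. Letting $n\to\infty$ in \eqref{identity} gives
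\[
\frac{a_2^2(x+b_2l)^2}{Q_2}=c^2\,\frac{a_1^2(x+b_1l)^2}{Q_1}.
\]
Both fractions are in lowest terms. So $b_1=b_2$ and $c^2a_1^2Q_2=a_2^2Q_1$. Comparing coefficients gives $a_2=c^2a_1$, and then $e_1=c^2e_2$. Thus
\[
(p+1)^2-p\,\tau_\p(\pi)=c^2\big((p+1)^2-p\,\tau_{\pb}(\pi)\big)
\]
for all $\pi$ in a thick set. This proves Theorem \ref{local}, and with it Theorem \ref{main} and Corollary \ref{dimension}. \qed

\subsection{Concluding remarks and open questions}\leavevmode
\begin{itemize}
\item[1)] Let $\mathfrak q\ne\bar{\mathfrak q}$. A form which is Steinberg at $\mathfrak q$ and unramified at $\bar{\mathfrak q}$ is always genuine. So for such spaces of newforms Theorem \ref{main} bounds the whole dimension, which is $o(k)$ for almost all $k$.

\item[2)] The argument gives no rate of convergence, and it does not rule out an exceptional set of weights of density zero. Such a set enters whenever we discard the weights which are $p$-adically close to a null set of fibres. It would be interesting to remove it, and to obtain a power saving.

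\item[3)] Finis, Grunewald and Tirao \cite{FGT} ask whether, at level one, only finitely many forms are neither twisted base changes nor CM. We do not answer this. Our method needs a set of integer points $(k,m_1,m_2)$ which fills a positive proportion of a surface. Finiteness would require control of the integer points on curves and of the isolated ones.
\end{itemize}

\begin{thebibliography}{HLTT}

\bibitem[AW]{AW} K. Ardakov and S. Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014); arXiv:1308.5104.

\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Be]{Be} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[BB]{BB} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\QQ_p)$}, Ast\'erisque 330 (2010).

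\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BP]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[CM]{CM} F. Calegari and B. Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[ChM]{ChM} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. 146 (1997).

\bibitem[Co]{Co} P. Colmez, \emph{Repr\'esentations de $\GL_2(\QQ_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).

\bibitem[Do]{Do} G. Dospinescu, \emph{Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique}, Math. Ann. 354 (2012).

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v sk\=unas and B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine Angew. Math. 801 (2023).

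\bibitem[Dw]{Dw} B. Dwork, \emph{On exponents of $p$-adic differential modules}, J. Reine Angew. Math. 484 (1997).

\bibitem[DR]{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem[El]{El} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).

\bibitem[Em1]{Em1} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[Em2]{Em2} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).

\bibitem[FGT]{FGT} T. Finis, F. Grunewald and P. Tirao, \emph{The cohomology of lattices in $\SL(2,\CC)$}, Experiment. Math. 19 (2010); arXiv:0808.1204.

\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024); arXiv:2201.11190.

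\bibitem[GN]{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem[He]{He} G. Henniart, \emph{Repr\'esentations $\ell$-adiques ab\'eliennes}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Birkh\"auser, 1982.

\bibitem[Hi]{Hi} H. Hida, \emph{$p$-adic ordinary Hecke algebras for $\GL(2)$}, Ann. Inst. Fourier 44 (1994).

\bibitem[HY]{HY} X. Hou and J. You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012).

\bibitem[Hu]{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $\GL_2$ and mod $p$ representations of $\GL_2(\QQ_p)$}, J. Eur. Math. Soc. 23 (2021).

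\bibitem[Kar]{Kar} C. Karabulut, \emph{From binary Hermitian forms to parabolic cocycles of Euclidean Bianchi groups}, arXiv:2103.11462.

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Kie]{Kie} R. Kiehl, \emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES 33 (1967).

\bibitem[Kis]{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Ma]{Ma} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. 175 (2012).

\bibitem[Pan1]{Pan1} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022); arXiv:1901.07166.

\bibitem[Pan2]{Pan2} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, preprint, 2020.

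\bibitem[Pas]{Pas} V. Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013); arXiv:1005.2008.

\bibitem[RS]{RS} A. Rahm and M. H. \c Seng\"un, \emph{On level one cuspidal Bianchi modular forms}, LMS J. Comput. Math. 16 (2013).

\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Se]{Se} V. Serban, \emph{A finiteness result for $p$-adic families of Bianchi modular forms}, arXiv:1902.03217.

\end{thebibliography}

\end{document}
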